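\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\def\Diff{\mathrm{Diff}}
\def\Int{\operatorname{Int}}
\def\val{\operatorname{val}}
\def\dist{\operatorname{dist}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}

\begin{document}

\title{Topologically stable heterodimensional tangencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the converse of Nitecki's topological stability theorem is false, even up to conjugacy. Every closed manifold $M$ with $\dim M\geq 5$ carries a continuum of pairwise non-conjugate topologically stable $C^\infty$ diffeomorphisms, none of which is conjugate to a structurally stable one. For $\dim M\geq 3$, we also find a nonempty open subset of $\Diff^2(M)$ whose elements have the shadowing property but are not structurally stable.
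\end{abstract}
\maketitle

\section{Introduction}

This paper uses heterodimensional tangencies to separate topological stability and shadowing from structural stability. We first recall these three notions. Throughout, $M$ is a closed connected $C^\infty$ Riemannian manifold of dimension $d$, and conjugacy means topological conjugacy.

A diffeomorphism is \emph{$C^r$ structurally stable} if it is conjugate to all its neighbors in $\Diff^r(M)$. For $r=1$, this is equivalent to Axiom A together with the strong transversality condition \cite{Rob71,Ro76,Ma88}.

A homeomorphism $f$ of $M$ is \emph{topologically stable} if, for each $\varepsilon>0$, every homeomorphism $g$ sufficiently $C^0$ close to $f$ admits a continuous map $h:M\to M$ with
$$h\circ g=f\circ h,\qquad \sup_{p\in M}\dist(h(p),p)\leq\varepsilon .$$
Walters \cite{Wa70} established this property for Anosov diffeomorphisms. Nitecki \cite{Ni71} proved that every diffeomorphism with Axiom A and strong transversality is topologically stable.

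A sequence $(y_k)_{k\in\Z}$ is a \emph{$\delta$-pseudo-orbit} if $\dist(f(y_k),y_{k+1})\leq\delta$ for all $k$. It is \emph{$\varepsilon$-shadowed} if some $y$ satisfies $\dist(f^k(y),y_k)\leq\varepsilon$ for all $k$. The \emph{shadowing property} requires that, for each $\varepsilon>0$, all $\delta$-pseudo-orbits be $\varepsilon$-shadowed once $\delta$ is small. It follows from topological stability when $d\geq2$ \cite{Wa78}.

Topological stability is invariant under conjugacy, while hyperbolicity is not. So the converse problem for Nitecki's theorem takes the following form.

\begin{question}\label{q1}
Is every topologically stable diffeomorphism conjugate to a structurally stable diffeomorphism?
\end{question}

The earlier results on this problem all point to a positive answer.
\begin{description}
\item[Low dimensions \cite{Ya80,FH84}] Yano showed that the topologically stable homeomorphisms of the circle are exactly the conjugates of Morse--Smale diffeomorphisms. Fleming and Hurley obtained a converse theorem for flows on surfaces.
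\item[Necessary conditions \cite{Hu84a}] In any dimension, Hurley derived from topological stability several qualitative properties of Axiom A systems.
\item[Additional stability \cite{Hu84b,Mo91}] Hurley proved that structural and topological stability together imply Axiom A and strong transversality. Moriyasu reached the same conclusion on the $C^1$ interior of the set of topologically stable diffeomorphisms.
\end{description}
As far as we know, Question \ref{q1} has been open in every dimension $d\geq2$. Our main result answers it negatively.

\begin{maintheorem}\label{thmA}
If $d\geq5$, then there is a topologically stable $f\in\Diff^\infty(M)$ such that
\begin{enumerate}[\rm (1)]
\item the chain recurrent set of $f$ consists of finitely many hyperbolic fixed points;
\item $f$ is not conjugate to a Kupka--Smale diffeomorphism of any closed smooth manifold.
\end{enumerate}
In particular, $f$ is not conjugate to a $C^r$ structurally stable diffeomorphism for any $1\leq r\leq\infty$.
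\end{maintheorem}

The last assertion follows from (2) because Kupka--Smale diffeomorphisms are $C^r$ dense. Since $\Diff^r(M)$ is separable, its structurally stable elements form countably many conjugacy classes. The next theorem shows that Question \ref{q1} cannot be repaired by using another countable list of models.

\begin{maintheorem}\label{thmB}
If $d\geq5$, then there is a continuum of pairwise non-conjugate diffeomorphisms of $M$ with the properties in Theorem \ref{thmA}.
\end{maintheorem}

There is a parallel problem for shadowing. Sakai \cite{Sa94} proved that the $C^1$ interior of the set of diffeomorphisms with the shadowing property consists of the structurally stable ones. The conjecture of Abdenur and D\'iaz \cite{AD07}, as it is usually quoted, says that a $C^1$ generic diffeomorphism with the shadowing property is structurally stable. See \cite{Ti15} for a quantitative converse.

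\begin{question}\label{q2}
For $r\geq2$, does $C^r$ robust shadowing imply structural stability? Does shadowing imply structural stability for $C^r$ generic diffeomorphisms?
\end{question}

Both answers are negative.

\begin{maintheorem}\label{thmC}
If $d\geq3$, then there is a nonempty open set $\mathcal O\subset\Diff^2(M)$ such that every $g\in\mathcal O$ has the following properties.
\begin{enumerate}[\rm (1)]
\item $g$ satisfies Axiom A without cycles and has a heterodimensional tangency.
\item There is $L>0$ such that every $\delta$-pseudo-orbit of $g$ with small $\delta$ is $L\sqrt\delta$-shadowed.
\end{enumerate}
For $2\leq r\leq\infty$, no element of $\mathcal O\cap\Diff^r(M)$ is $C^r$ structurally stable.
\end{maintheorem}

Our approach comes from the work of Kiriki and Soma \cite{KS12}. They considered basic sets of unstable indices $d-1$ and $1$. An unstable manifold of the first and a stable manifold of the second are hypersurfaces, so their intersection is locally the zero set of one function of $d-1$ variables. A critical zero is a \emph{heterodimensional tangency}. A non-degenerate one is \emph{elliptic} if its Hessian is definite, and \emph{hyperbolic} otherwise. Kiriki and Soma produced tangencies from \emph{spherical intersections}, that is, from $(d-2)$-spheres of transverse intersection. They then made elliptic tangencies $C^2$ robust by applying Newhouse's Gap Lemma \cite{Ne79} along an arc of tangencies.

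For Theorems \ref{thmA} and \ref{thmB}, we degenerate a spherical intersection to a tangency along a set which is not a manifold. For Theorem \ref{thmC}, we run their robustness argument at a hyperbolic tangency and keep all elliptic ones away.

It is known that a tangency at which the invariant manifolds cross topologically can be compatible with shadowing; see Petrov and Pilyugin \cite{PP15} and the general criterion of Murakami \cite{Mu24}. The point of Theorem \ref{thmC} is that this happens on an open set. The geometric topology in Section \ref{S4} is classical \cite{Da86}. We do not settle Question \ref{q1} for $d=2,3,4$, nor the original $C^1$ conjecture of Abdenur and D\'iaz.

\subsection*{Outline of the proof of Theorem \ref{thmA}}
We start with a Morse--Smale diffeomorphism $F$ having saddles $Q$ and $P$ of indices $d-1$ and $1$. In a wandering box, we push $W^u(Q)$ across $W^s(P)$ so that they meet along a level set of a function $\varphi$ (Section \ref{S2}). The new diffeomorphism is topologically stable if small changes of the value of $\varphi$ can be realized continuously by small changes of its variable (Proposition \ref{criterion}).

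When the level set is a regular $(d-2)$-sphere, this condition is obvious. For $d\geq5$, the sphere contains a continuum which can be shrunk to a point by homeomorphisms of $\R^{d-1}$, but not by homeomorphisms of the sphere. Collapsing it preserves the condition and turns the level set into a non-manifold (Proposition \ref{pinch}). Such a heteroclinic set cannot occur for a Kupka--Smale diffeomorphism.

\section{Heteroclinic intersections prescribed by a function}\label{S2}

This section sets up the model used for all three theorems. Let $d\geq3$, $n=d-1$ and $S^n=\R^n\cup\{\infty\}$. Let $Y$ be the linear vector field, extended to $S^n$, whose flow is $x\mapsto 32^{-t}x$. Fix a smooth even function $v:\R\to[-1,1]$ which equals $-1$ for $|z|\geq21$ and whose zeros are $\pm10$ and $\pm20$, all simple. The zeros $10,-20$ are repelling and the zeros $-10,20$ are attracting. Let $a$ be the time-one map of $v\partial_z$.

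Take a Morse--Smale gradient flow on $M$. A small level sphere around a sink gives a flow box $S^n\times[-40,40]$ in which the vector field is $-\partial_z$. We choose $\infty\in S^n$ on an orbit coming from a source. In this box, replace the vector field by $\chi(z)Y(x)+v(z)\partial_z$, where $\chi$ equals $1$ on $[-30,30]$ and vanishes near $\pm40$.

Eight hyperbolic zeros appear: the sinks $(0,20)$, $(0,-10)$, the sources $(\infty,10)$, $(\infty,-20)$, and the saddles
$$P=(0,10),\quad Q=(\infty,-10),\quad (\infty,20),\quad (0,-20).$$
No orbit joins a new saddle to a saddle, and the connections between old saddles are unchanged. Hence the time-one map $F$ is a Morse--Smale diffeomorphism whose periodic points are fixed. On $S^n\times[-25,25]$ we have $F(x,z)=(x/32,a(z))$, and
$$W^s(P,F)=\R^n\times\{10\},\qquad W^u(Q,F)=(S^n\setminus\{0\})\times\{-10\}.$$
We write $x(p)$ and $z(p)$ for the coordinates of a point $p$.

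Fix a closed round ball $B\subset\{1/2<|x|<2\}$, and put
\begin{gather*}
U=B\times[-18,18],\qquad \hat U=\{1/2\leq|x|\leq2\}\times[-19,19],\\
\mathcal T=\{|x|\leq1/4\}\times[-19,21].
\end{gather*}
Let $\tau_t$ be the flow of a smooth vector field on $\R$ which is supported in $(-18,18)$ and equals $\partial_z$ on $[-17,17]$. A $C^\infty$ function $\varphi:S^n\to[0,25]$ supported in $\Int B$ is called \emph{admissible}. It defines a diffeomorphism $T=T_\varphi$ of $M$, supported in $\Int U$, by $T(x,z)=(x,\tau_{\varphi(x)}(z))$. Note that
\begin{equation}\label{shift}
T(x,z)=(x,z+\varphi(x))\qquad\text{if } |z+10|\leq2.
\end{equation}

\begin{lemma}\label{once}
Let $f_0$ be a diffeomorphism with $f_0(\hat U\cup\mathcal T)\subset\Int\mathcal T$, for example $f_0=F$. Let $g$ be a homeomorphism $C^0$ close to $f_0\circ T$, and put $g_0=g\circ T^{-1}$. For small $\delta$, each $\delta$-pseudo-orbit of $g$ or $g_0$ visits $\hat U$ at most once. For $p\in\hat U$,
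\begin{equation}\label{split}
g^k(p)=g_0^k(T(p))\quad(k\geq1),\qquad g^k(p)=g_0^k(p)\quad(k\leq0).
\end{equation}
The maps $g$ and $g_0$ have the same chain recurrent set and coincide near it.
\end{lemma}

\begin{proof}
Since $T$ preserves the compact set $\hat U\cup\mathcal T$, both maps send this set into $\Int\mathcal T$, which is disjoint from $\hat U$. This proves the first claim. The others follow from it because $g=g_0$ outside $U$.
\end{proof}

For hyperbolic periodic points $q,p$ of a diffeomorphism $f$, define the \emph{heteroclinic set}
$$H_f(q,p)=\{(y,y')\in W^u(q,f)\times W^s(p,f)\,;\ y=y'\}.$$
Here each factor carries its topology as an immersed manifold.

\begin{lemma}\label{invariant}
Suppose that $\Phi$ conjugates $f$ to $f'$ and that the periodic points $q,p,\Phi(q),\Phi(p)$ are hyperbolic. Then $H_f(q,p)$ is homeomorphic to $H_{f'}(\Phi(q),\Phi(p))$. If $f'$ is Kupka--Smale, then $H_f(q,p)$ is a topological manifold, possibly empty.
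\end{lemma}

\begin{proof}
The maps $\Phi^{\pm1}$ send small local stable manifolds into local stable manifolds, which are embedded. By iteration, $\Phi$ restricts to a homeomorphism between the immersed stable manifolds. The same holds for unstable manifolds. If $f'$ is Kupka--Smale, then its heteroclinic sets are transverse preimages of the diagonal of $M\times M$, and hence are manifolds.
\end{proof}

\section{A criterion for topological stability}\label{S3}

In this section, we reduce the topological stability of $F\circ T_\varphi$ to a condition on $\varphi$. An admissible function $\varphi$ has the \emph{lifting property} if, for every $\varepsilon>0$, there are $\delta>0$ and a continuous map
$$r:\{(x,t)\,;\ \varphi(x)\in[18,22],\ |t-\varphi(x)|\leq\delta\}\to\R^n$$
such that $\varphi(r(x,t))=t$ and $|r(x,t)-x|\leq\varepsilon$.

\begin{proposition}\label{criterion}
If $\varphi$ has the lifting property, then $f=F\circ T_\varphi$ is topologically stable.
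\end{proposition}

\begin{proof}
Call two points $q,q'\in\hat U$ \emph{forward matched} if their $z$-coordinates are equal, or both at least $10.5$, or both at most $9.5$. In the first case, $\dist(F^k(q),F^k(q'))=O(32^{-k})$ for $k\geq0$. In the other cases, both points lie in a fixed compact subset of the basin of one sink. Therefore:
\begin{enumerate}[(a)]
\item $\dist(F^k(q),F^k(q'))\to0$ as $k\to+\infty$, uniformly over forward matched pairs.
\item For such pairs, $\sup_{k\geq0}\dist(F^k(q),F^k(q'))\to0$ as $\dist(q,q')\to0$.
\end{enumerate}
Here (b) follows from (a) and the uniform continuity of finitely many iterates. \emph{Backward matched} pairs are defined with $-9.5$ and $-10.5$ in place of $10.5$ and $9.5$. They satisfy (a) and (b) for $F^{-1}$.

Let $g$ be a homeomorphism close to $f$. We write $o(1)$ for quantities which can be made uniformly small by taking $g$ close enough to $f$. The homeomorphism $g_0=g\circ T^{-1}$ is close to $F$. By Nitecki's theorem, there is a continuous map $h_0$, at distance $o(1)$ from the identity, with $h_0\circ g_0=F\circ h_0$. In particular, we may assume that
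\begin{equation}\label{outside}
T(h_0(p))=h_0(p)\qquad\text{for all }p\notin\Int U.
\end{equation}
We will correct $h_0$ along the orbits which meet $U$.

\smallskip\noindent\textbf{(I) Correction on $U$.}
For $p\in U$, put $p^-=h_0(p)$ and $p^+=h_0(T(p))$. Consider the closed sets
$$U^-=\{p\in U;\ |z(p)+10|\leq1\},\qquad U^+=\{p\in U;\ |z(T(p))-10|\leq1\}.$$
We construct a continuous map $y=(\xi,\zeta):U\to\hat U$, at distance $o(1)$ from the inclusion, such that
\begin{equation}\label{conditions}
\begin{cases}
y(p)=h_0(p)&\text{for }p\in\partial U,\\
z(y(p))=z(p^-)&\text{for }p\in U^-,\\
z(T(y(p)))=z(p^+)&\text{for }p\in U^+.
\end{cases}
\end{equation}

Let $p\in U^-\cap U^+$. By \eqref{shift}, $\varphi(x(p))\in[18,22]$, and the number $t(p)=z(p^+)-z(p^-)$ equals $\varphi(x(p))+o(1)$. The lifting property gives a continuous map $\xi(p)=r(x(p),t(p))$ on $U^-\cap U^+$ with
$$\varphi(\xi(p))=t(p),\qquad \xi(p)-x(p)=o(1).$$
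The set $\partial U$ is disjoint from $U^-\cap U^+$, and we put $\xi(p)=x(p^-)$ there. By the Tietze theorem, $\xi$ extends continuously to $U$ with $\xi-x=o(1)$.

Next, put
$$\zeta(p)=z(p^-)\ \text{ on }U^-\cup\partial U,\qquad \zeta(p)=\tau_{-\varphi(\xi(p))}(z(p^+))\ \text{ on }U^+.$$
The two formulas agree on $U^-\cap U^+$ by \eqref{shift} and the choice of $\xi$. They agree on $\partial U\cap U^+$ because there $p^+=p^-=(\xi(p),z(p^-))$, and this point is fixed by $T$. Both give $\zeta-z=o(1)$. Another Tietze extension yields $y$ satisfying \eqref{conditions}.

The pair $(y(p),p^-)$ is backward matched for every $p\in U$. Indeed, this follows from \eqref{conditions} if $p\in U^-$. Otherwise $|z(p)+10|>1$, and both points are close to $p$. In the same way, $(T(y(p)),p^+)$ is forward matched. The two points of each pair are at distance $o(1)$.

\smallskip\noindent\textbf{(II) Extension along orbits.}
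The sets $g^k(U)$ are pairwise disjoint by Lemma \ref{once}. Define
$$h(g^k(p))=f^k(y(p))\qquad(p\in U,\ k\in\Z),$$
and put $h=h_0$ elsewhere. The equality $h\circ g=f\circ h$ holds on the orbit of $U$ by definition. Off this orbit, $g=g_0$, and the equality follows from \eqref{outside}.

By \eqref{split}, applied to $f$ and to $g$, we have for $p\in U$
$$
\bigl(h(g^k(p)),\,h_0(g^k(p))\bigr)=
\begin{cases}
\bigl(F^k(T(y(p))),\,F^k(p^+)\bigr)&\text{if }k\geq1,\\
\bigl(F^k(y(p)),\,F^k(p^-)\bigr)&\text{if }k\leq0.
\end{cases}
$$
In particular, $h=h_0$ on the boundary of each $g^k(U)$. So the map which equals $h$ on $\bigcup_{|k|\leq K}g^k(U)$ and $h_0$ elsewhere is continuous. By (a), these maps converge uniformly to $h$ as $K\to\infty$, and thus $h$ is continuous. By (b), $h$ is at distance $o(1)$ from $h_0$, and hence from the identity.
\end{proof}

\section{Pinching of spherical intersections}\label{S4}

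Assume now that $d\geq5$, and put $m=d-2\geq3$. We will construct functions with the lifting property which have a non-manifold level set. A subset of $\R^n$ is \emph{smoothly cellular} if it is the intersection of smoothly embedded closed $n$-balls $E_i$ with $E_{i+1}\subset\Int E_i$. The next two lemmas are classical. We include proofs because we need their smooth versions.

\begin{lemma}\label{continuum}
There is a continuum $Z\subset\R^m$ such that $Z\times\{0\}$ is smoothly cellular in $\R^{m+1}$, while the quotient space $\R^m/Z$ is not locally Euclidean at the point $[Z]$.
\end{lemma}

\begin{proof}
If $\R^m/Z$ is locally Euclidean at $[Z]$, then $S^m\setminus Z$ is simply connected at infinity, since $m\geq3$. So it suffices to find $Z$ with the first property for which this fails.

For $m=3$, take the Whitehead continuum. Its complement is the Whitehead manifold, which is not simply connected at infinity \cite{Wh35,Da86}. It is the intersection of smooth solid tori $N_i$ such that $N_{i+1}\subset\Int N_i$ and the core of $N_{i+1}$ is null-homotopic in $N_i$. Put $\hat N_i=N_i\times[-1/i,1/i]$. In a $4$-manifold, homotopic embedded circles are isotopic. Hence the core of $N_{i+1}$ lies in the interior of a smooth ball in $\Int\hat N_i$. Moreover, $\hat N_{i+1}$ can be compressed into any neighborhood of this core by a diffeomorphism supported in $\Int\hat N_i$. Thus there are smooth balls $E_i$ with $\hat N_{i+1}\subset\Int E_i$ and $E_i\subset\Int\hat N_i$.

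For $m\geq4$, there is a compact contractible smooth $m$-manifold $Z$ with $\pi_1(\partial Z)\neq1$ such that $Z\times[0,1]$, with rounded corners, is diffeomorphic to a ball. For $m=4$, this is Mazur's manifold \cite{Maz61}. For $m\geq5$, contractible manifolds with non-simply connected boundary exist by \cite{Ke69}, and the product is a ball by the $h$-cobordism theorem \cite{Sm62}. The manifold $Z$ lies in the boundary of this ball, so it embeds smoothly in $\R^m$. Let $Z_i$ be obtained by adding to $Z$ exterior collars whose widths decrease to $0$. The products $Z_i\times[-1/i,1/i]$, with rounded corners, are the required balls. The end of $S^m\setminus Z$ is $\partial Z\times(0,1)$, so this complement is not simply connected at infinity.
\end{proof}

\begin{lemma}[cf.\ \cite{Br60}]\label{collapse}
Let $Z'\subset\R^n$ be smoothly cellular and contained in the interior of a closed ball $D$. There is a uniform limit $\pi$ of diffeomorphisms supported in $\Int D$ which maps $Z'$ to a point $o\in\Int D$ and maps $\R^n\setminus Z'$ diffeomorphically onto $\R^n\setminus\{o\}$.
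\end{lemma}

\begin{proof}
We may assume that $E_1\subset\Int D$. Choose concentric round balls $E_i'\subset\Int E_1$ $(i\geq2)$ shrinking strictly to a point $o$. By the disk theorem, a diffeomorphism $\pi_1$ supported in $\Int E_1$ sends $E_2$ onto $E_2'$. Inductively, compose $\pi_{i-1}$ with a diffeomorphism supported in $\Int E_i'$ to obtain $\pi_i$ with $\pi_i(E_{i+1})=E_{i+1}'$. All later maps agree with $\pi_i$ outside $E_{i+1}$ and send $E_{i+1}$ onto $E'_{i+1}$. Hence $\pi=\lim\pi_i$ has the stated properties.
\end{proof}

Let $\operatorname{Sing}(X)$ denote the closed set of points at which a space $X$ is not locally Euclidean.

\begin{proposition}\label{pinch}
Let $C$ be a nonempty compact nowhere dense subset of $S^m$. There is an admissible function $\varphi$ such that
\begin{enumerate}[\rm (1)]
\item $X=\varphi^{-1}(20)$ is connected, and the set of accumulation points of $\operatorname{Sing}(X)$ is homeomorphic to $C$;
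\item $\varphi$ has the lifting property.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose an admissible function $\rho$, radial about the center of $B$, for which $A=\rho^{-1}([16,24])$ is a spherical shell without critical points. Put $\Sigma=\rho^{-1}(20)$. For $F\circ T_\rho$, the set $\Sigma\times\{-10\}$ is a spherical intersection of $W^u(Q)$ and $W^s(P)$. Identify $A$ with $\Sigma\times[16,24]$ so that $\rho$ is the second coordinate, and regard $C$ as a subset of $\Sigma$.

Take pairwise disjoint closed round balls $D_j\subset\rho^{-1}((19,21))\setminus C$, centered on $\Sigma$, whose radii tend to $0$ and which accumulate exactly on $C$. Using a chart of $\Sigma$, place a copy $Z_j$ of $Z$ in $\Sigma\cap\Int D_j$. It is smoothly cellular in $\R^n$ by Lemma \ref{continuum}. Define $\pi:S^n\to S^n$ on $D_j$ by collapsing $Z_j$ to a point $o_j$ as in Lemma \ref{collapse}, and let $\pi$ be the identity elsewhere.

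Since the radii tend to $0$, the map $\pi$ is a uniform limit of homeomorphisms. Its nontrivial fibers are the sets $Z_j\subset\Sigma$. Put $X=\pi(\Sigma)$. The family $\{D_j\}$ is locally finite off $\Sigma$, so $\pi$ maps $S^n\setminus\Sigma$ diffeomorphically onto $S^n\setminus X$. Hence $\rho=\psi\circ\pi$ for a continuous function $\psi$ which is $C^\infty$ outside $\psi^{-1}(20)=X$.

We make $\psi$ smooth by changing its values. For $k\geq1$, let $\theta_k:[0,25]\to\R$ be a smooth function which vanishes for $|t-20|\leq1/k$ and has positive derivative elsewhere. Each $\theta_k\circ\psi$ is $C^\infty$. Choose $\epsilon_k>0$ so small that both $\sum\epsilon_k\theta_k$ and $\sum\epsilon_k\theta_k\circ\psi$ converge in the $C^\infty$ topology. Let $\theta$ be a smooth increasing homeomorphism of $[0,25]$ which equals $20+\sum\epsilon_k\theta_k$ near $20$ and the identity outside $(19,21)$. Then $\varphi=\theta\circ\psi$ is admissible, $\varphi^{-1}(20)=X$, and
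\begin{equation}\label{factor}
\varphi\circ\pi=\theta\circ\rho.
\end{equation}

The space $X$ is the quotient of $\Sigma$ obtained by collapsing each $Z_j$. It is connected, and it is locally Euclidean outside the closed set $C\cup\{o_j;\,j\geq1\}$. Each $o_j$ is singular by Lemma \ref{continuum}. So this closed set equals $\operatorname{Sing}(X)$, which proves (1).

For (2), let $\sigma$ be the inverse of a homeomorphism close to $\pi$, so that $\pi\circ\sigma$ is close to the identity. Suppose that $\varphi(x)\in[18,22]$. By \eqref{factor}, $\theta(\rho(\sigma(x)))=\varphi(\pi(\sigma(x)))$ is close to $\varphi(x)$. Hence $\sigma(x)\in A$. Write $\sigma(x)=(\sigma_1(x),\sigma_2(x))\in\Sigma\times[16,24]$, and for $|t-\varphi(x)|\leq\delta\leq1$ put
$$r(x,t)=\pi\bigl(\sigma_1(x),\theta^{-1}(t)\bigr).$$
This map is continuous, and $\varphi(r(x,t))=t$ by \eqref{factor}. Both $t$ and $\theta(\sigma_2(x))$ are close to $\varphi(x)$. By the uniform continuity of $\theta^{-1}$ and $\pi$, the point $r(x,t)$ is close to $\pi(\sigma(x))$, and hence to $x$. Suitable choices of $\sigma$ and $\delta$ make this distance uniformly smaller than any given $\varepsilon$.
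\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{S5}

\begin{proof}[Proof of Theorem \ref{thmA}]
Take any $C$ and $\varphi$ as in Proposition \ref{pinch}, and put $f=f_C=F\circ T_\varphi$. This $C^\infty$ diffeomorphism is topologically stable by Proposition \ref{criterion}. Assertion (1) follows from Lemma \ref{once}.

An orbit of $f$ which misses $U$ is an orbit of $F$, so it does not join $Q$ to $P$. By \eqref{split}, a point $p\in\hat U$ belongs to $W^u(Q,f)$ exactly when $z(p)=-10$, and to $W^s(P,f)$ exactly when $z(T(p))=10$. Thus, by \eqref{shift},
$$W^u(Q,f)\cap W^s(P,f)\cap\hat U=X\times\{-10\}.$$
This compact subset of $\Int U$ lies in the embedded disks $B\times\{-10\}\subset W^u(Q,f)$ and $T^{-1}(B\times\{10\})\subset W^s(P,f)$. Each heteroclinic orbit meets it exactly once. It follows that
\begin{equation}\label{HX}
H_f(Q,P)\ \text{ is homeomorphic to }\ X\times\Z .
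\end{equation}
Since $\operatorname{Sing}(X)\neq\emptyset$, this space is not a manifold. Lemma \ref{invariant} now gives (2).
\end{proof}

\section{Proof of Theorem \ref{thmB}}\label{S6}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $\mathcal N$ be an infinite subset of $\{3,4,\dots\}$. For each $k\in\mathcal N$, take a star with $k$ straight arms in $\R^2\subset S^m$, so that the stars are disjoint and converge to a point outside all of them. Let $C_{\mathcal N}$ be the closure of their union. These compact nowhere dense sets are pairwise non-homeomorphic, as one sees from their components.

Put $f=f_{C_{\mathcal N}}$. By \eqref{HX} and Proposition \ref{pinch} (1), the homeomorphism type of $H_f(Q,P)$ determines that of $X$, and therefore determines $\mathcal N$. Each of our diffeomorphisms has only finitely many pairs of fixed points. By Lemma \ref{invariant}, a conjugacy class thus contains $f_{C_{\mathcal N}}$ for only finitely many $\mathcal N$. There is a continuum of sets $\mathcal N$, so there is a continuum of classes.
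\end{proof}

\section{Thick horseshoes and tangencies of hyperbolic type}\label{S7}

We return to the case $d\geq3$. In this section, we replace $P$ and $Q$ by thick horseshoes and create a robust tangency between them.

Put $\Delta=\{|x|\leq2\}$ and $I=[9,11]$. For $j=-1,0,1$, put
$$c_j=10+0.65j,\qquad I_j=[c_j-0.3,\,c_j+0.3].$$
Let $\ell_j$ be the affine map with $\ell_j(I_j)=I$ which is decreasing for $j=0$ and increasing otherwise. The map $F$ sends $\{|x|\leq4\}\times I$ onto $\{|x|\leq1/8\}\times a(I)$, and $I\subset\Int a(I)$. As in Smale's construction, we make the tube $F(\Delta\times I)$ thin and bend it into the shape of the letter N inside the latter cylinder, keeping its ends fixed. By isotopy extension, we obtain a diffeomorphism $\Psi$ supported in the interior of $\{|x|\leq4\}\times I$ such that
\begin{itemize}
\item near $\Delta\times I_j$, we have $F\circ\Psi(x,z)=(d_j+L_jx,\ell_j(z))$, where $d_j\in\R^n$ and $L_j$ is linear with $\|L_j\|\leq1/32$;
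\item $F\circ\Psi$ sends $\Delta\times(I\setminus\bigcup_jI_j)$ outside $S^n\times I$.
\end{itemize}
The involution $\iota(x,z)=(x/|x|^2,-z)$ satisfies $\iota F\iota=F^{-1}$ on $S^n\times[-22,22]$. Put
$$f_0=(\iota\Psi^{-1}\iota)\circ F\circ\Psi,$$
where the first factor is extended to $M$ by the identity. Then $\iota f_0\iota=f_0^{-1}$ on the same region. Moreover, $f_0=F\circ\Psi$ on its part where $|x|\leq4$, so Lemma \ref{once} applies to $f_0$. The maximal invariant set $\Lambda^+$ of $f_0$ in $\Delta\times I$ is a horseshoe of index $1$, and $\Lambda^-=\iota(\Lambda^+)$ is a horseshoe of index $d-1$.

\begin{lemma}\label{AS}
The diffeomorphism $f_0$ satisfies Axiom A and strong transversality. The compact set $K=\Delta\times([-19,19]\setminus\bigcup_j\Int I_j)$ lies in the union of the basins of its sinks.
\end{lemma}

\begin{proof}
Outside the invariant shell $S^n\times(-20,20)$, we have $f_0=F$. Consider a forward orbit in the shell. If it enters $\{|x|\leq4\}$, then it stays in $\{|x|\leq1/8\}$ from the next step on. Either it remains in $\Delta\times I$ and tends to $\Lambda^+$, or it eventually follows $F$ to a sink. The second case occurs for all points of $K$.

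Suppose instead that the orbit stays in $\{|x|>4\}$. If $z\geq10$, then it is an orbit of $F$ with $x=\infty$ and tends to a fixed point. If $z<10$, then it enters the forward invariant set $S^n\times(-I)$. It then stays in $\iota(\Delta\times I)$ and tends to $\Lambda^-$. Backward orbits are described by symmetry. So the limit set is hyperbolic: it consists of $\Lambda^\pm$ and the fixed points of $F$ other than $P,Q$.

An orbit in the shell coming from $\Lambda^+$ or $(0,-20)$ lies in $\{|x|\leq4\}$. It tends to a sink unless it is contained in $\Lambda^+$. An orbit coming from $\Lambda^-$ lies in $S^n\times(-I)$, so it tends to a sink or to $\Lambda^-$. In the last case it is contained in $\Lambda^-$, by symmetry. Hence the only connections between pieces of saddle type are those of $F$ outside the shell. They are transverse and form no cycle. A hyperbolic limit set without cycles implies Axiom A \cite{Ne72}.
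\end{proof}

Fix an admissible function $\varphi$ whose only critical point in $\varphi^{-1}([17,23])$ is a point $x_0$ with
$$\varphi(x_0+y)=20+y_1^2-|y'|^2\qquad\text{for small } y=(y_1,y')\in\R\times\R^{n-1}.$$
For instance, its graph can have two peaks higher than $23$ joined by a pass at height $20$. Fix $0<b<1$ such that the formula holds near $R=\{x_0+y;\ |y_1|\leq b,\ |y'|\leq b\}$.

Let $\kappa>0$ be a small constant depending only on $\varphi$. Let $\mathcal O$ be a $C^2$ open neighborhood of $f_0\circ T_\varphi$, chosen small after $\kappa$. For $g\in\mathcal O$, put $g_0=g\circ T_\varphi^{-1}$. The conclusions of Lemma \ref{AS} are $C^1$ open, so they hold for $g_0$. From now on, $o(1)$ denotes quantities which tend uniformly to $0$ as $\mathcal O$ shrinks.

Let $\mathcal G$ be the set of $C^1$ functions $s:\Delta\to\R$ with $|Ds|\leq\kappa$ and $\operatorname{Lip}(Ds)\leq\kappa$. Fix closed intervals $\hat I_j\subset\Int I$ and $\hat I$, slightly larger than $I_j$ and $I$, such that $f_0$ is affine on $\Delta\times\hat I_j$ and $\hat I\subset\Int\ell_j(\hat I_j)$. Write $g_0=(\alpha,\beta)$ on $\Delta\times\hat I_j$. For $s\in\mathcal G$ with values in $\hat I$, the equation $\beta(x,z)=s(\alpha(x,z))$ has a unique solution $z=\Gamma_js(x)\in\hat I_j$. With $q=(x,\Gamma_js(x))$, differentiation gives
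$$D\Gamma_js(x)=G\bigl(q,Ds(\alpha(q))\bigr),\qquad G(q,\nu)=\frac{\nu\alpha_x(q)-\beta_x(q)}{\beta_z(q)-\nu\alpha_z(q)}.$$
For $|\nu|\leq\kappa$, the map $G$ is within $C^1$ distance $o(1)$ of $(q,\nu)\mapsto\pm0.3\,\nu L_j$. Hence $\Gamma_js\in\mathcal G$. If $s$ depends on a parameter $t$, then
\begin{equation}\label{dt}
\partial_t\Gamma_js(x)=\frac{\partial_ts(\alpha(q))}{\beta_z(q)-Ds(\alpha(q))\,\alpha_z(q)}.
\end{equation}
Applied to linear interpolations, this shows that $\Gamma_j$ preserves or reverses the order of functions and contracts uniform distances by a factor at most $1/3$.

For a word $\omega=j_0\cdots j_{l-1}$ and a constant function $t\in\hat I$, put $s_{\omega,t}=\Gamma_{j_0}\cdots\Gamma_{j_{l-1}}t$. For an infinite word $\omega$, the functions given by its initial segments converge to a function $s_\omega\in\mathcal G$ independent of $t$. The graph of $s_\omega$ lies in the $g_0$-stable manifold of a point of the continuation $\Lambda^+_g$. This point can be taken periodic if $\omega$ is periodic.

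\begin{lemma}\label{graphs}
If $\mathcal O$ is small, then the following hold for each $g\in\mathcal O$.
\begin{enumerate}[\rm (1)]
\item There are numbers $\lambda_\omega>0$, indexed by finite words, such that
$$\lambda_\emptyset=1,\qquad 0.29\leq\lambda_{\omega j}/\lambda_\omega\leq0.31,\qquad \lambda_\omega\leq|\partial_ts_{\omega,t}(x)|\leq1.01\lambda_\omega .$$
\item There is $L>0$ such that every $q\in\hat U$ lies on the graph of some $s\in\mathcal G$ whose points $q'$ all satisfy
$$\dist(g_0^k(q'),g_0^k(q))\leq L\dist(q',q)\qquad(k\geq0).$$
If $z(q)\notin I$, this inequality also holds for all $q'\in\hat U$ with $|z(q')-z(q)|\leq0.05$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Call $(q_k,\nu_k)_{0\leq k\leq l}$ an \emph{$\omega$-chain} if $|\nu_l|\leq\kappa$ and
$$q_k\in\Delta\times\hat I_{j_k},\quad q_{k+1}=g_0(q_k),\quad \nu_k=G(q_k,\nu_{k+1})\qquad(k<l).$$
Its \emph{weight} is $\prod_{k<l}|\beta_z(q_k)-\nu_{k+1}\alpha_z(q_k)|^{-1}$. By \eqref{dt}, each $|\partial_ts_{\omega,t}(x)|$ is such a weight.

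Given two $\omega$-chains, let $a_k$, $b_k$, $e_k$ be the distances between their $x$-coordinates, their $z$-coordinates and their slopes $\nu_k$. For $k<l$,
$$a_{k+1}\leq\tfrac1{10}(a_k+b_k),\qquad b_k\leq\tfrac13(a_k+b_{k+1}),\qquad e_k\leq a_k+b_k+\tfrac12e_{k+1}.$$
Summing gives $\sum(a_k+b_k)\leq2(a_0+b_l)$ and $\sum e_k\leq2\sum(a_k+b_k)+2e_l$. Both sums are therefore bounded independently of $\omega$. The function $\log|\beta_z-\nu\alpha_z|$ has Lipschitz constant $o(1)$, since it is constant for $f_0$. Thus the ratio of the two weights is $1+o(1)$, uniformly in $\omega$. Let $\lambda_\omega$ be the infimum of the weights. The weight of an $\omega j$-chain is $0.3+o(1)$ times that of an $\omega$-chain, and (1) follows.

(2) The compact set $K$ is attracted to hyperbolic sinks of $g_0$, so $\|Dg_0^k\|$ is bounded on $K$ for $k\geq0$. The components of $K$ are convex, which proves the last claim.

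Let $l\leq\infty$ be the first time at which $g_0^l(q)\notin\Delta\times\bigcup_jI_j$, and let $\omega$ be the itinerary of $q$ before that time. Take the constant $s=z(q)$ if $l=0$, take $s=s_{\omega,z(g_0^l(q))}$ if $0<l<\infty$, and take $s=s_\omega$ if $l=\infty$. During the first $l$ steps, $g_0$ sends each graph into the next and contracts $x$-distances by a factor at most $1/2$. If $l$ is finite, then the last graph is a horizontal disk in $K$. This gives the inequality.
\end{proof}

The same construction applies to $\iota g_0^{-1}\iota$. Taking images by $\iota$, we obtain graphs of functions $u$, $u_{\omega',t'}$ $(t'\in\hat I)$ and $u_{\omega'}$ with the corresponding properties for $g_0^{-1}$ and $\Lambda^-_g$. We denote their constants by $\lambda'_{\omega'}$. On $B$, both $|Du|$ and $\operatorname{Lip}(Du)$ are $O(\kappa)$. When $|u+10|\leq2$, formula \eqref{shift} shows that $T(\operatorname{graph}u)$ meets $\operatorname{graph}s$ over the zero set of
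$$w=u+\varphi-s .$$

Since $\kappa$ is small, $w$ is strictly convex in $y_1$ and strictly concave in $y'$ on $R$. By the minimax theorem, it has a saddle point in $R$. This point is interior, because $Dw$ is close to $D\varphi$ on $\partial R$. Hence
$$\val(w)=\min_{|y_1|\leq b}\ \max_{|y'|\leq b}\ w(x_0+y)$$
is a critical value of $w$. The functional $\val$ is monotone and commutes with the addition of constants. It takes the place of the coordinate along the arc of tangencies in \cite{KS12}, and the next proof is a version of the Gap Lemma.

\begin{proposition}\label{gap}
For each $g\in\mathcal O$, there are infinite words $\omega,\omega'$ with $\val(u_{\omega'}+\varphi-s_\omega)=0$.
\end{proposition}

\begin{proof}
For finite words, put $V_{\omega,\omega'}(t,t')=\val(u_{\omega',t'}+\varphi-s_{\omega,t})$. By Lemma \ref{graphs} (1), this function is monotone in each variable, in a direction independent of the other variable. Its difference quotients in $t$ and $t'$ have absolute values in $[\lambda_\omega,1.01\lambda_\omega]$ and $[\lambda'_{\omega'},1.01\lambda'_{\omega'}]$ respectively.

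Put $J=[9.2,10.8]$. Say that $(\omega,\omega')$ is \emph{linked} if $1/4\leq\lambda_\omega/\lambda'_{\omega'}\leq4$ and $V_{\omega,\omega'}$ has a zero in $J\times J$. The pair of empty words is linked, since $V_{\emptyset,\emptyset}(t,t')=20-t-t'$. We claim that, if $(\omega,\omega')$ is linked and $\lambda_\omega\geq\lambda'_{\omega'}$, then $(\omega j,\omega')$ is linked for some $j$. The condition on the ratio holds for every $j$.

Let $(t,t')\in J\times J$ be a zero of $V=V_{\omega,\omega'}$. We first arrange that $|t-c_j|\leq0.235$ for some $j$. If this fails, then $t$ lies in one of the two gaps $(t_1,t_2)$, of length $0.18$, between these three intervals. The values $V(t_1,t')$ and $V(t_2,t')$ have opposite signs, and their absolute values are at most $0.18\cdot1.01\lambda_\omega<0.8\lambda'_{\omega'}$. We can move $t'$ by $0.8$ within $J$ in at least one direction. This changes both values in the same direction by at least $0.8\lambda'_{\omega'}$, so one of them passes through $0$. We replace $(t,t')$ by this new zero.

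The functions $\Gamma_j(9.2)$ and $\Gamma_j(10.8)$ are within $o(1)$ of the two constants $c_j\pm0.24$, so they lie on opposite sides of $t$. Hence $s_{\omega j,9.2}$ and $s_{\omega j,10.8}$ lie on opposite sides of $s_{\omega,t}$. By the monotonicity of $\val$ and the Intermediate Value Theorem, $V_{\omega j,\omega'}(\cdot,t')$ vanishes somewhere in $J$. This proves the claim.

If $\lambda_\omega<\lambda'_{\omega'}$, we extend $\omega'$ in the same way. Repeating the process makes both words grow without bound, since the ratio stays in $[1/4,4]$. The limit words satisfy the required equality.
\end{proof}

\section{Proof of Theorem \ref{thmC}}\label{S8}

We keep the notation of Section \ref{S7}. The following lemma is where the hyperbolic type of the tangency is needed.

\begin{lemma}\label{open}
There is $\eta>0$ with the following property. Let $w=u+\varphi-s$ be as above. If $\varphi(x)\in[17,23]$ and $|w(x)|\leq\eta$, then $w$ has a zero in $B$ within distance $\sqrt{2|w(x)|}$ of $x$.
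\end{lemma}

\begin{proof}
Suppose that $w(x)<0$. It suffices to find a unit vector $e$ such that $w(x+te)\geq w(x)+t^2/2$ for $0\leq t\leq t_0$, where $t_0>0$ is uniform. If $|x-x_0|\leq b/2$, take $e$ along the $y_1$-axis with $Dw(x)e\geq0$. The inequality then follows from $\operatorname{Lip}(Dw-D\varphi)\leq1$. Otherwise $|D\varphi(x)|$ is bounded below by a positive constant, and the direction of the gradient of $\varphi$ works because $\kappa$ is small. If $w(x)>0$, use a direction in the $y'$-space or the negative gradient instead.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $g\in\mathcal O$. By Lemmas \ref{once} and \ref{AS}, its chain recurrent set is hyperbolic. So $g$ satisfies Axiom A without cycles. Take $\omega,\omega'$ from Proposition \ref{gap}. By \eqref{split}, the parts over $B$ of $\operatorname{graph}u_{\omega'}$ and $T^{-1}(\operatorname{graph}s_\omega)$ lie in an unstable manifold of $\Lambda_g^-$ and a stable manifold of $\Lambda_g^+$ for $g$. They are tangent, since $w=u_{\omega'}+\varphi-s_\omega$ has a critical zero. This proves (1).

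For (2), we use the fact that Axiom A and strong transversality imply Lipschitz shadowing \cite{Pi99}: every $\delta$-pseudo-orbit of $g_0$ with small $\delta$ is $O(\delta)$-shadowed. The constants may depend on $g$. Let $(y_k)$ be a $\delta$-pseudo-orbit of $g$. If it misses $U$, then it is a pseudo-orbit of $g_0$. A shadowing orbit of $g_0$ misses the support of $T$, and hence is an orbit of $g$.

Otherwise, we may assume that $y_0\in U$. By Lemma \ref{once}, no other $y_k$ lies in $U$. So $(\dots,y_{-1},y_0)$ and $(T(y_0),y_1,\dots)$ are one-sided $\delta$-pseudo-orbits of $g_0$. They are $O(\delta)$-shadowed by the backward $g_0$-orbit of a point $p\in\hat U$ and the forward $g_0$-orbit of a point $q\in\hat U$. In particular, $\dist(T(p),q)=O(\delta)$. Let $u$ and $s$ be the graphs through $p$ and $q$ given by Lemma \ref{graphs} (2). We choose a point $y$ as follows.
\begin{itemize}
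\item If $z(q)\notin I$, put $y=p$.
\item If $z(q)\in I$ and $z(p)\notin-I$, put $y=T^{-1}(q)$.
\item If $z(q)\in I$ and $z(p)\in-I$, then $\varphi(x(p))\in[17,23]$, and $w=u+\varphi-s$ is $O(\delta)$ at $x(p)$. Lemma \ref{open} gives a zero $x'$ of $w$ within $O(\sqrt\delta)$ of $x(p)$. Put $y=(x',u(x'))$, so that $T(y)\in\operatorname{graph}s$.
\end{itemize}
In each case, Lemma \ref{graphs} (2) and its backward version give
$$\sup_{k\leq0}\dist(g_0^k(y),g_0^k(p))=O(\sqrt\delta),\qquad \sup_{k\geq0}\dist(g_0^k(T(y)),g_0^k(q))=O(\sqrt\delta).$$
By \eqref{split}, the $g$-orbit of $y$ shadows $(y_k)$ within $O(\sqrt\delta)$.

It remains to exclude structural stability. Let $g\in\mathcal O$ be of class $C^\infty$. Replace the words in Proposition \ref{gap} by periodic words with the same long initial segments. The corresponding $w$ is $C^\infty$, and $c=\val(w)$ is as small as we wish. Fix a bump function $\chi_R$ which equals $1$ near $R$ and is supported in $\varphi^{-1}((19,21))$. Then $g'=g_0\circ T_{\varphi-c\chi_R}$ is $C^\infty$ close to $g$.

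For $g'$, the invariant manifolds of the two periodic points meet over the zero set of $w-c$ in $R$. By the Morse Lemma, their heteroclinic set has an open subset homeomorphic to a neighborhood of the vertex of the cone $\{y_1^2=|y'|^2\}$. This is not a manifold, so $g'$ is not conjugate to a Kupka--Smale diffeomorphism by Lemma \ref{invariant}. Such maps $g'$ are dense in $\mathcal O\cap\Diff^r(M)$, and so are Kupka--Smale diffeomorphisms. Hence no conjugacy class has an interior point in $\mathcal O\cap\Diff^r(M)$.
\end{proof}

\end{document}
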